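\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks=true]{hyperref}
\usepackage{geometry}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}
\newtheorem{letterthm}{Theorem}
\renewcommand{\theletterthm}{\Alph{letterthm}}
\newtheorem{lettercor}[letterthm]{Corollary}
\theoremstyle{definition}
\newtheorem*{defn*}{Definition}
\newtheorem*{notation}{Notation}

\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cH}{\mathcal H}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fg}{\mathfrak g}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Leb}{\operatorname{Leb}}
\newcommand{\Ad}{\operatorname{Ad}}
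\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\hull}[1]{\langle #1\rangle}

\title{Invariant convexities on lattices of semisimple Lie groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that an irreducible lattice $\Gamma$ in a higher-rank semisimple Lie group with finite center is never diffuse in the sense of Bowditch. Equivalently, $\Gamma$ carries no locally invariant order. This strengthens the theorem of Deroin--Hurtado that $\Gamma$ is not left orderable, and gives an independent proof of it. We also prove that every conjugation invariant subsemigroup of $\Gamma$ is a subgroup, which extends Margulis' normal subgroup theorem to semigroups. Both results follow from a dichotomy of Nevo--Zimmer type for translation invariant notions of convexity on $\Gamma$.
\end{abstract}

\maketitle

\section{Introduction and statement of the main results}

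A landmark in the study of one-dimensional actions of lattices is the theorem of Deroin--Hurtado \cite{DH20}: an irreducible lattice in a higher-rank semisimple Lie group with finite center is not left orderable. Important special cases were obtained earlier by Witte \cite{Wi94} and Lifschitz--Witte Morris \cite{LW08}. The proof in \cite{DH20} converts a left order into an action on the real line and uses this action throughout.

Orderability has a geometric weakening for which no such action is available. Given elements $\gamma$ and $s\neq e$ of a group, call $\gamma$ the \emph{midpoint} of $\gamma s$ and $\gamma s^{-1}$. A point of a subset $X$ is \emph{extreme} if it is not the midpoint of two points of $X$. The group is \emph{diffuse} if every nonempty finite subset has an extreme point. This notion is due to Bowditch \cite{Bo00}, who asked for two extreme points. Linnell--Witte Morris \cite{LW14} showed that the two definitions agree, and that they are equivalent to the existence of a \emph{locally invariant order}, that is, a partial order such that $\gamma\prec\gamma s$ or $\gamma\prec\gamma s^{-1}$ whenever $s\ne e$. Left orderable groups are diffuse. Diffuse groups have unique products, so their group algebras over fields have no zero divisors and only trivial units.

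Diffuseness is strictly weaker than orderability, by an example of Dunfield in \cite{KR16}, and it is common in negative curvature \cite{De97,Bo00,Ch06}. Kionke--Raimbault \cite{KR16} proved that every lattice in $\mathrm{SO}(n,1)$, $\mathrm{SU}(n,1)$ or $\mathrm{Sp}(n,1)$ has a diffuse subgroup of finite index. In particular, property (T) is no obstruction. In higher rank, a given lattice may fail to be diffuse because it contains torsion, or an amenable subgroup that is not locally indicable \cite{LW14}. To our knowledge, it has remained open whether any irreducible higher-rank lattice is diffuse, and even whether $\SL_3(\Z)$ has a diffuse subgroup of finite index. Our first result settles this problem.

\begin{notation}
Throughout, $G$ is a connected semisimple Lie group with finite center, without compact factors and of real rank at least two. Simple factors of rank one are allowed. We let $\Gamma<G$ be any irreducible lattice, uniform or not.
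\end{notation}

\begin{letterthm}\label{main diffuse}
There is a finite subset of $\Gamma$ from which every element of $\Gamma$ is obtained by repeatedly taking midpoints. In particular, $\Gamma$ is not diffuse.
\end{letterthm}

Theorem \ref{main diffuse} is deduced from a structure theorem about the following objects.

\begin{defn*}
A \emph{convexity} on $\Gamma$ is a conjugation invariant family $\cE$ of nonempty finite subsets of $\Gamma$. A subset $X\subset\Gamma$ is \emph{convex} if for all $\gamma\in\Gamma$ and $E\in\cE$, the inclusion $\gamma E\subset X$ implies $\gamma\in X$. The \emph{hull} $\hull X$ is the smallest convex set containing $X$. When $G$ has trivial center, we call $\cE$ \emph{generic} if every proper Zariski closed subset of $G$ is disjoint from some member of $\cE$.
\end{defn*}

\begin{letterthm}\label{main structure}
Assume that $G$ has trivial center, and let $\cE$ be a generic convexity on $\Gamma$. Then at least one of the following holds.
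\begin{itemize}
\item The group $\Gamma$ is the hull of a finite set.
\item There are opposite maximal proper parabolic subgroups $L\ltimes U^+$ and $L\ltimes U^-$ and a continuous function $\Psi:G\to[-\infty,\infty)$, left $U^-$-invariant, right $U^+$-invariant and finite exactly on $U^-LU^+$, such that
\begin{equation}\label{eq:main}
\forall E\in\cE,\ \forall x,y\in G,\qquad \Psi(x^{-1}y)\leq\max_{g\in E}\Psi(x^{-1}gy).
\end{equation}
\end{itemize}
\end{letterthm}

The function to keep in mind is $\Psi(h)=\log|h_{11}|$ on $\SL_n(\R)$. To prove Theorem \ref{main diffuse}, we take for $\cE$ the family of all sets $\{s,s^{-1}\}$ with $s\neq e$ and we rule out \eqref{eq:main}.

The statement of Theorem \ref{main structure} is modelled on the theorem of Boutonnet--Houdayer \cite[Theorem B]{BH19}, by which an ergodic stationary action of a higher-rank lattice on a von Neumann algebra either preserves the state or contains a copy of some $\mathrm L^\infty(G/Q)$. We do not use their theorem, but one step of our proof resembles its mechanism, which goes back to Margulis \cite{Ma91} and Nevo--Zimmer \cite{NZ02}. One passes to the limit along a \emph{singular} one-parameter subgroup. The unipotent coordinates are contracted away, and the ergodic theorem leaves an object that is governed by the Levi subgroup. The resulting boundary alternative is then excluded by looking at how lattice elements move points of $G/Q$. Here the stationary state is replaced by a distance, which measures how large a ball must be in order to contain a given element in its hull.

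Let us outline the proof. If this new distance agrees with the original one on all singular segments of some type, the mechanism above produces $\Psi$. Otherwise, Haar-typical singular segments of every type can be shortened by a definite proportion. For a suitable Finsler metric, any two points are joined by a geodesic made of singular segments. A singular segment can be translated by its Levi subgroup at negligible cost, and one hopes that the translates are typical. Averaging along the centralizer of a singular element in order to reach the Haar measure is also a key step in the work of Brown--Fisher--Hurtado \cite{BFH22}. The hope fails along closed orbits of intermediate subgroups and in the cusps, and we cannot afford to lose any multiplicative constant there. The main technical point is that the convexity itself allows us to perturb a path at sparse places, and that these perturbations destroy both obstructions (Propositions \ref{prop:segments} and \ref{prop:stairs}).

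Applying Theorem \ref{main structure} to a family of singletons, we obtain the following.

\begin{letterthm}\label{main semigroup}
Every nonempty conjugation invariant subsemigroup of $\Gamma$ is a subgroup. It is either central or of finite index.
\end{letterthm}

For subgroups this is Margulis' normal subgroup theorem \cite[Chapter IV]{Ma91}, which we reprove without using amenability of a quotient or property (T). The extensions of that theorem to stabilizers and characters \cite{SZ94,BH19,MY26} do not address semigroups. Witte \cite{Wi98} proved that the conjugation invariant subsemigroups of $G$ itself are subgroups, and conjectured the analogous statement for rational points of semisimple groups in characteristic zero. For lattices such as $\SL_n(\Z)$, unipotent elements offer other approaches. We know of no earlier result that covers all lattices, in particular the uniform ones.

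We record the consequences for orders. The second assertion in (i) is the theorem of \cite{DH20}, in the case of finite center.

\begin{lettercor}\label{main orders}
The following assertions hold.
\begin{itemize}
\item[$(\rm i)$] $\Gamma$ has no locally invariant order. In particular, it is not left orderable.
\item[$(\rm ii)$] For every $s\in\Gamma$, some nonempty product of conjugates of $s$ is trivial. In particular, equality is the only bi-invariant partial order on $\Gamma$.
\end{itemize}
\end{lettercor}

We do not decide whether some higher-rank lattice has unique products. By Theorem \ref{main diffuse}, such a lattice would separate the unique product property from diffuseness.

\tableofcontents

\section{Preliminaries}

From now on, except where stated otherwise in Section \ref{section:results}, $G$ has trivial center. It is then the identity component of the group of real points of a connected algebraic group.

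\subsection{Structure theory}\label{subsection:structure}

We use the following standard facts \cite{Ma91,Zi84}. The lattice $\Gamma$ is Zariski dense and contains loxodromic (that is, $\R$-regular) elements. Its product with any simple factor of $G$ is dense. Its nontrivial elements project nontrivially to every simple factor. By Moore's theorem, every noncompact closed subgroup of $G$ acts ergodically on $\Gamma\backslash G$. We write $\mathrm dx$ for the invariant probability measure on this space.

Fix a maximal compact subgroup $K$, a closed Weyl chamber $\fa^+\subset\fa$, the set of simple roots $\Pi$ and the minimal parabolic subgroup $MAN$. Let $W$ be the Weyl group, $w_0$ its longest element and $\kappa:G\to\fa^+$ the Cartan projection. Exterior powers of $\fg$ carry their usual Euclidean norms, for which $K$ is orthogonal and $A$ is symmetric. Let $v_\chi$ be a unit vector in the top exterior power of $\operatorname{Lie}(N)$. It generates an irreducible module $V_\chi$, whose highest weight $\chi$ is strictly dominant. Set
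\[|g|=\log\|g\|_{V_\chi}=\chi(\kappa(g)),\qquad d(x,y)=|x^{-1}y|.\]
Then $d$ is a left invariant proper pseudometric on $G$, and $|k|=0$ for $k\in K$.

For $\alpha\in\Pi$, let $H_\alpha\in\fa^+$ be the element killed by the other simple roots and normalized by $\chi(H_\alpha)=1$. When $\alpha$ is fixed we write $a_t=\exp(tH_\alpha)$, so that $|a_t|=|t|$. Let $L$ be the centralizer of $H_\alpha$ and $W_L$ its Weyl group. Let $Q=LU^+$ and $Q^-=LU^-$ be the associated parabolic subgroups, where $a_{-t}u^+a_t\to e$ and $a_tu^-a_{-t}\to e$ as $t\to+\infty$ for $u^\pm\in U^\pm$. The big cell $\cO=U^-LU^+$ is Zariski open, and the components $u^\pm(g)$ of $g\in\cO$ are regular functions on it. The complement of $\cO$ is the union of the sets $Q^-wQ$ with $w\in W\setminus W_L$.

Let $L^+$ be the product of the noncompact simple factors of $L$. It is nontrivial because the rank is at least two, and $L=L^+(K\cap L)\{a_t\}$.

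\subsection{Reduced distances}

Let $\cE$ be a convexity. Left and right translations of $\Gamma$ preserve convex sets, so they commute with taking hulls. Let $\rho$ be a $\Gamma$-invariant pseudometric on $G$ with $d\le\rho\le C_0d$ for some $C_0\geq1$. Its \emph{reduced distance} is
\[\lambda(x,y)=\min\{r\geq0\mid e\in\hull{B(x,y,r)}\},\qquad B(x,y,r)=\{\gamma\in\Gamma\mid\rho(x,\gamma y)\le r\}.\]
The minimum exists because the sets $B(x,y,r)$ are finite. We do not claim that $\lambda$ is symmetric.

\begin{lem}\label{lem:reduced}
The following assertions hold.
\begin{itemize}
\item[$(\rm i)$] $\lambda$ is $\Gamma$-invariant, satisfies the triangle inequality, and $0\le\lambda\le\rho$. In particular, it is $C_0$-Lipschitz for $d$ in each variable.
\item[$(\rm ii)$] For all $x,y\in G$, $\gamma\in\Gamma$ and $E\in\cE$, we have $\lambda(x,\gamma y)\le\max_{g\in E}\lambda(x,\gamma gy)$.
\item[$(\rm iii)$] If $\Gamma$ is not the hull of a finite set, there are $\gamma\in\Gamma$ with $\lambda(e,\gamma)=\rho(e,\gamma)$ arbitrarily large.
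\end{itemize}
\end{lem}

\begin{proof}
Invariance follows from $B(\gamma x,\gamma y,r)=\gamma B(x,y,r)\gamma^{-1}$. If $e\in\hull X$ and $e\in\hull Y$, then $X\subset\hull{XY}$ and so $e\in\hull{XY}$. Since $B(x,y,r)B(y,z,r')\subset B(x,z,r+r')$, this proves the triangle inequality. The rest of (i) is clear.

Since $B(x,\gamma y,r)=B(x,y,r)\gamma^{-1}$, we have $\lambda(x,\gamma y)\le r$ if and only if $\gamma\in\hull{B(x,y,r)}$. This gives (ii). It also shows that if $\lambda(e,\gamma)<\rho(e,\gamma)$, then $\gamma$ lies in the hull of strictly shorter elements. If this holds outside a ball, then by induction $\Gamma$ is the hull of that ball. This gives (iii).
\end{proof}

\subsection{Polynomial trajectories}

Fix $\alpha\in\Pi$ and nonzero nilpotent elements $X_1,\dots,X_k$ spanning $\operatorname{Lie}(L^+)$. Let $\nu_\tau$ be the law of $\exp(t_1X_1)\cdots\exp(t_kX_k)$, where $(t_1,\dots,t_k)$ is uniform in $[0,\tau]^k$. On the support of $\nu_\tau$ we have $|\theta|=O(\log\tau)$ as $\tau\to\infty$.

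\begin{lem}\label{lem:linearization}
Let $f$ be a bounded continuous real function on $\Gamma\backslash G$ and let $\eps>0$. There are $R_0>0$, a finite sum $V$ of exterior powers of $\fg$ and a closed discrete $\Gamma$-invariant set $\Sigma\subset V$, no element of which is fixed by a simple factor of $G$, with the following property. For all $x\in G$ and $\tau\geq R_0$, one of the following holds:
\begin{itemize}
\item[$(\rm a)$] $\int f(x\theta)\dd\nu_\tau(\theta)\le\int f\dd x+\eps$;
\item[$(\rm b)$] some $v\in x^{-1}\Sigma$ satisfies $\|v\|\le R_0$ and $\max_i\|X_iv\|\le R_0/\tau$.
\end{itemize}
\end{lem}

\begin{proof}
We recall the linearization theorems of \cite[Sections 2--4, in particular Theorems 2.2 and 4.1]{Sh96}, which rest on \cite{Ra91,DM93}. There is a countable family $\cH$ of nontrivial proper closed connected subgroups $H<G$, each meeting $\Gamma$ in a lattice, with the following properties. For a generator $p_H$ of the top exterior power of $\operatorname{Lie}(H)$, the orbit $\Gamma p_H$ is closed and discrete. Say that $(x,\tau)$ is \emph{$(H,R)$-trapped} if some $p\in\Gamma p_H$ satisfies $\|(x\theta)^{-1}p\|\le R$ for all $\theta$ in the support of $\nu_\tau$. Then:
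\begin{enumerate}
\item There is a finite set $\cH_0\subset\cH$ such that for every $\delta>0$ there is a compact set $\Omega$ with $\nu_\tau\{\theta\mid\Gamma x\theta\notin\Omega\}<\delta$, unless $(x,\tau)$ is $(H,1)$-trapped for some $H\in\cH_0$.
\item Let $m\neq\mathrm dx$ be a probability measure on $\Gamma\backslash G$ that is invariant under a nontrivial unipotent one-parameter subgroup. There are $H\in\cH$ and a compact set $C$ with $m(C)>0$ such that for every $\delta>0$ there are $R$ and a neighborhood $C'$ of $C$ with $\nu_\tau\{\theta\mid\Gamma x\theta\in C'\}<\delta$, unless $(x,\tau)$ is $(H,R)$-trapped.
\end{enumerate}

Enumerate $\cH=\{H_1,H_2,\dots\}$. We claim that for some $n$, (a) holds for every pair $(x,\tau)$ with $\tau\geq n$ that is not $(H_j,n)$-trapped for any $j\le n$. Otherwise, take counterexamples $(x_n,\tau_n)$ and consider the images of $\nu_{\tau_n}$ under $\theta\mapsto\Gamma x_n\theta$. They form a tight sequence by (1). Any limit is invariant under $\exp(\R X_k)$, and hence equals $\mathrm dx$ by (2). This is a contradiction.

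Put $\Sigma=\bigcup_{j\le n}\Gamma p_{H_j}$. If $(x,\tau)$ is $(H_j,n)$-trapped by $p$, and $v=x^{-1}p$, then each polynomial $t\mapsto\exp(-tX_i)v$ is bounded by $n$ on $[0,\tau]$. This gives (b) for a suitable $R_0\geq n$.

Finally, suppose that $p_H$ is fixed by a simple factor $G_1$. Then the closed discrete set $\Gamma p_H=\Gamma G_1p_H$ contains $Gp_H$. So $p_H$ is fixed by $G$ and $H$ is normal. As $H$ meets $\Gamma$ in a lattice, this contradicts irreducibility.
\end{proof}

\subsection{Quantitative nondivergence}

We will use the theorem of Kleinbock--Margulis \cite{KM98} in its version for Besicovitch metric spaces \cite[Theorem 2.2]{Kl08}. We only need the case of an ultrametric Cantor set.

\begin{thm}\label{thm:KM}
Let $\Xi$ be the boundary of a rooted tree in which all vertices have the same number of children, and let $\mu$ be its uniform measure. Let $h:\Xi\to\mathrm{GL}_n(\R)$ be continuous. Assume that there are $C,\beta>0$ and $0<c\le1$ such that for every nonzero primitive subgroup $\Delta<\Z^n$, the covolume $F(\omega)$ of $h(\omega)\Delta$ satisfies $\sup_\Xi F\geq c$ and
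\begin{equation}\label{eq:good}
\mu\{\omega\in Z\mid F(\omega)<\delta\sup\nolimits_ZF\}\le C\delta^\beta\mu(Z)
\end{equation}
for all cylinders $Z$ and all $\delta>0$. Then for $0<\delta\le c$, the probability that $h(\omega)\Z^n$ contains a nonzero vector of norm less than $\delta$ is at most $C'(\delta/c)^\beta$, where $C'$ depends only on $C$, $n$ and the tree.
\end{thm}

\section{Singular segments}\label{section:segments}

In this section and the next one, $\cE$ is a generic convexity and $\lambda$ is the reduced distance of a $\Gamma$-invariant pseudometric $\rho$ with $d\le\rho\le C_0d$. Fix $\alpha\in\Pi$. We show that a bound for typical singular segments holds, with the same constant, for all singular segments that stay in a compact set.

\begin{prop}\label{prop:segments}
Assume that $\int\lambda(x,xa_{T_0})\dd x<bT_0$ for some $T_0,b>0$. Then for every compact set $\Omega\subset\Gamma\backslash G$ there is $C_\Omega$ such that for all $x\in G$ and $r\geq0$,
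\[\lambda(x,xa_r)\le br+3C_0\Leb\{t\in[0,r]\mid\Gamma xa_t\notin\Omega\}+C_\Omega.\]
\end{prop}

We use exponential coordinates on $U^\pm$ in a basis of eigenvectors of $\operatorname{ad}H_\alpha$. The norm of a polynomial is the largest absolute value of its coefficients.

\begin{lem}\label{lem:position}
Let $\Omega\subset\Gamma\backslash G$ be compact and let $D,n\geq1$. Let $q$ be the dimension of the space of polynomials of degree at most $D$ on $U^\pm$. There are $\eta>0$, a compact set $\cC\subset\cO$ containing $e$ and, for each $y\in G$ with $\Gamma y\in\Omega$, sets $E_1(y),\dots,E_n(y)\in\cE$ such that:
\begin{itemize}
\item[$(\rm i)$] $y^{-1}E_m(y)y\subset\cC$ for all $m$;
\item[$(\rm ii)$] for either sign and every polynomial $F$ of degree at most $D$ on $U^\pm$, all but at most $q$ indices $m$ satisfy $|F(u^\pm(y^{-1}\gamma y))|\geq\eta\|F\|$ for all $\gamma\in E_m(y)$.
\end{itemize}
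\end{lem}

\begin{proof}
Fix $y$. We choose the sets $E_m$ inductively so that $y^{-1}E_my\subset\cO$ and so that, for either sign, the evaluations at the points $u^\pm(y^{-1}\gamma y)$ are linearly independent whenever at most $q$ elements $\gamma$ are taken from sets with distinct indices. At each step the new set has to avoid finitely many proper Zariski closed subsets, which is possible because $\cE$ is generic.

If $q$ indices violated (ii), then $F$ would be small at $q$ points whose evaluations form a basis. So (ii) holds for some $\eta>0$. The same sets and a common $\eta$ work in a neighborhood of $y$. We conclude by compactness, using the sets $\gamma E_m(y)\gamma^{-1}$ at the point $\gamma y$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:segments}]
Put $f(x)=\lambda(x,xa_{T_0})/T_0$. This is a continuous function on $\Gamma\backslash G$ with values in $[0,C_0]$. Cutting a segment into pieces of length $T_0$ and averaging over the position of the first cut, we get
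\begin{equation}\label{eq:integral}
\lambda(x,xa_r)\le\int_0^rf(xa_t)\dd t+2C_0T_0.
\end{equation}
Choose $\eps>0$ with $\int f\dd x+(1+2C_0)\eps<b$, and take $V,\Sigma,R_0$ from Lemma \ref{lem:linearization}.

For $\Gamma y\in\Omega$, let $\Sigma(y)$ be the set of vectors of norm at most $2R_0$ in $y^{-1}\Sigma$. These sets have cardinality bounded by some $n_0$, and their union is compact. For $v$ in this union, consider the polynomial
\[F_v(u^+,u^-)=\sum_i\|X_i(u^-)^{-1}u^+v\|^2\]
on $U^+\times U^-$. Its degree is bounded by some $D$. It is not zero. Otherwise $v$ would be fixed by $gL^+g^{-1}$ for all $g$ in the dense set $U^+U^-L$, and hence by a simple factor of $G$. By compactness, $\|F_v\|\geq c_0>0$. For $0\le t\le T$, set
\[F_{v,t}(u^+,u^-)=F_v(a_{-t}u^+a_t,\;a_{T-t}u^-a_{t-T}).\]
There is $C_1>0$ such that
\begin{equation}\label{eq:rescaled}
\|F_{v,t}\|\geq c_0/\tau,\qquad\text{where }\tau=e^{C_1T}.
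\end{equation}
Apply Lemma \ref{lem:position} with $n\geq2n_0q/\eps$. We fix an integer $J$, to be specified later, and let $T\to\infty$. The symbols $o(\cdot)$ and $O(\cdot)$ below are uniform in everything except the data fixed so far, which include $J$.

Let $y_0\in G$ and $y_j=y_0a_{jT}$. We choose $\gamma_1,\dots,\gamma_{J-1}\in\Gamma$ successively and at random. If $\Gamma y_j\notin\Omega$, put $\gamma_j=e$. Otherwise, draw $m\in\{1,\dots,n\}$ uniformly and independently of the past. By Lemma \ref{lem:reduced}(ii), we may pick $\gamma_j\in E_m(y_j)$, as a function of the draws made so far, such that
\[\lambda(y_0,\gamma_1\cdots\gamma_jy_J)\geq\lambda(y_0,\gamma_1\cdots\gamma_{j-1}y_J).\]
Put $g_j=y_j^{-1}\gamma_jy_j\in\cC$, $w_j=a_Tg_1\cdots a_Tg_j$ and $w=w_{J-1}a_T$. Then $y_0w_j=\gamma_1\cdots\gamma_jy_j$, and
\begin{equation}\label{eq:monotone}
\lambda(y_0,y_J)\le\lambda(y_0,y_0w).
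\end{equation}

The first claim straightens this broken path.

\begin{claim}\label{claim:straight}
For large $T$, there is $z\in G$ with $\lambda(y_0,y_J)\le\lambda(z,za_{JT})+O(1)$ and with the following property. For $1\le j\le J-2$, there are $n_j^+=u^+(g_j)+o(1)$ in $U^+$, $n_j^-=u^-(g_{j+1})+o(1)$ in $U^-$ and a bounded element $l_j\in L$ such that for all $t$,
\begin{equation}\label{eq:frame}
\Gamma za_{jT+t}=\Gamma\,y_ja_t\,(a_{-t}n_j^+a_t)^{-1}(a_{T-t}n_j^-a_{t-T})\,l_j^{-1}.
\end{equation}
\end{claim}

\begin{proof}[Proof of Claim \ref{claim:straight}]
Consider elements of the form $u^-a_{iT}lu^+$ with $i\geq1$, $u^\pm=e+o(1)$ and $l\in L$ bounded. Multiplying such an element on the right by $ga_T$, with $g\in\cC$, gives an element of the same form with $i+1$ in place of $i$. Indeed, decompose $u^+g$ in $\cO$, then move its $U^-$-component to the left and its $U^+$-component to the right, where they are contracted. By induction, $w$ has this form with $i=J$. Put $z=y_0u^-(w)$. The inequality follows from \eqref{eq:monotone}.

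The same computation gives $w_j=u^-a_{jT}l_jn_j^+$, with $l_j$ and $n_j^+$ as in the statement. It also shows that $g_{j+1}a_T\cdots g_{J-1}a_T\in\tilde uQ$ for some $\tilde u=u^-(g_{j+1})+o(1)$ in $U^-$. Since $a_{-T}n_j^+a_T\to e$, we have $(a_{-T}n_j^+a_T)\tilde u\in n_j^-Q$ with $n_j^-=\tilde u+o(1)$. Thus $w\in u^-a_{(j+1)T}l_jn_j^-Q$. This determines $u^-(w)$:
\[u^-(w)a_{(j+1)T}=u^-a_{(j+1)T}l_jn_j^-l_j^{-1}=w_j(n_j^+)^{-1}a_Tn_j^-l_j^{-1}.\]
Multiplying on the left by $y_0$ and on the right by $a_{t-T}$ gives \eqref{eq:frame}.
\end{proof}

Write $l_j^{-1}=l_j'a_{\sigma_j}$, where $l_j'\in L^+(K\cap L)$ and $\sigma_j\in\R$ are bounded. Call $(j,t)$ \emph{admissible} if $1\le j\le J-2$, if $\sqrt T\le t\le T-\sqrt T$, and if $y_j$, $y_{j+1}$ and $y_ja_t$ project into $\Omega$. This condition is not random.

\begin{claim}\label{claim:typical}
For large $T$ and every admissible $(j,t)$, with probability at least $1-\eps$, alternative {\rm(a)} of Lemma \ref{lem:linearization} holds for $\tau=e^{C_1T}$ at the point $za_{jT+t-\sigma_j}$.
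\end{claim}

\begin{proof}[Proof of Claim \ref{claim:typical}]
Fix $v\in\Sigma(y_ja_t)$. View $F_{v,t}$ as a polynomial in $u^-$ whose coefficients are polynomials in $u^+$, and apply Lemma \ref{lem:position}(ii) to a coefficient of largest norm. With probability at least $1-q/n$ we get $\|F_{v,t}(u^+(g_j),\cdot)\|\geq\eta\|F_{v,t}\|$. Now apply the lemma to the next draw, conditionally on the previous ones. With probability at least $1-2n_0q/n\geq1-\eps$, we obtain
\[\forall v\in\Sigma(y_ja_t),\qquad F_{v,t}(u^+(g_j),u^-(g_{j+1}))\geq\eta^2\|F_{v,t}\|.\]
On this event, for large $T$, Claim \ref{claim:straight} and \eqref{eq:rescaled} give
\begin{equation}\label{eq:lower}
\forall v\in\Sigma(y_ja_t),\qquad F_{v,t}(n_j^+,n_j^-)\geq\eta^2c_0/(2\tau).
\end{equation}

Assume that this event occurs and that (b) holds. By \eqref{eq:frame}, there is $v\in(y_ja_t)^{-1}\Sigma$ such that, setting
\[v'=(a_{T-t}n_j^-a_{t-T})^{-1}(a_{-t}n_j^+a_t)v,\]
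the vector $(l_j')^{-1}v'$ has norm at most $R_0$ and is sent by each $X_i$ to a vector of norm at most $R_0/\tau$. Bounded elements of $L^+$ move such a vector by $O(1/\tau)$. The group $K\cap L$ is orthogonal, and $L$ normalizes $L^+$. Hence $\|v'\|\le R_0+o(1)$ and $\|X_iv'\|=O(1/\tau)$. The two factors in the definition of $v'$ tend to $e$ because $\sqrt T\le t\le T-\sqrt T$. So $v\in\Sigma(y_ja_t)$ and $F_{v,t}(n_j^+,n_j^-)=O(\tau^{-2})$. This contradicts \eqref{eq:lower}.
\end{proof}

Every $\theta$ in the support of $\nu_\tau$ commutes with $a_t$ and satisfies $|\theta|\le C_2T$, where $C_2$ does not depend on $J$. Claim \ref{claim:straight} and \eqref{eq:integral}, applied at $z\theta$, give
\[\lambda(y_0,y_J)\le\int_0^{JT}f(za_t\theta)\dd t+2C_0C_2T+O(1).\]
We average over $\theta$ and over the random draws. We use Claim \ref{claim:typical} at admissible pairs, and the bound $f\le C_0$ elsewhere. The shifts $\sigma_j$ cost $O(1)$. Setting
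\[\beta=\Leb\{t\in[0,JT]\mid\Gamma y_0a_t\notin\Omega\}+2T\,\#\{1\le j<J\mid\Gamma y_j\notin\Omega\},\]
we find
\[\lambda(y_0,y_J)\le JT\Big(\int f\dd x+\eps+C_0\eps\Big)+C_0\beta+2C_0(1+C_2)T+o(T).\]
Choose $J>2(1+C_2)/\eps$, and then fix $T$ large enough. We get $\lambda(y_0,y_J)\le bJT+C_0\beta$ for every $y_0\in G$.

Finally, given $x$ and $r$, choose $t_0\in[0,T)$ and cut $[t_0,r]$ into consecutive intervals of length $JT$ and a remainder. Sum the previous inequality over these intervals, and average over $t_0$. This gives the proposition with $C_\Omega=C_0(J+1)T$.
\end{proof}

\section{Staircases outside the cusps}\label{section:stairs}

Fix an ordering of $\Pi$. Given $k\in K$ and $H=\sum_\alpha t_\alpha H_\alpha\in\fa^+$, the \emph{staircase} from $k$ to $k\exp H$ is the path $k\exp H(t)$, $0\le t\le\chi(H)$, where $H(0)=0$ and $H(t)$ moves successively with velocity $H_\alpha$ for time $t_\alpha$. It consists of at most $|\Pi|$ singular segments.

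\begin{prop}\label{prop:stairs}
There is a constant $C_3$ with the following property. For all $T,\eps>0$, there is a compact set $\Omega\subset\Gamma\backslash G$ such that for all $J\geq1$ and all $\gamma_1,\dots,\gamma_J\in\Gamma$ with $|\gamma_j|\le T$, there are $k\in K$ and $H\in\fa^+$ satisfying:
\begin{itemize}
\item[$(\rm i)$] $\chi(H)\le\sum_j|\gamma_j|$;
\item[$(\rm ii)$] $\lambda(e,\gamma_1\cdots\gamma_J)\le\lambda(k,k\exp H)+C_3J$;
\item[$(\rm iii)$] the staircase from $k$ to $k\exp H$ spends time at most $\eps\chi(H)$ outside $\Omega$.
\end{itemize}
\end{prop}

If $\Gamma$ is uniform, this follows from the Cartan decomposition of $\gamma_1\cdots\gamma_J$, with $\Omega=\Gamma\backslash G$. In the non-uniform case we construct a Cantor set of candidates for $k$. The construction uses proximal elements in the manner of \cite{AMS95}, and the use of Theorem \ref{thm:KM} on a fractal follows \cite{KLW04}.

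\begin{proof}
Assume that $\Gamma$ is not uniform. By Margulis' arithmeticity theorem \cite[Chapter IX]{Ma91}, $\Ad\Gamma$ preserves a lattice $\fg_\Z\subset\fg$. By Mahler's criterion, for every $\delta>0$, the points $\Gamma x$ such that $\Ad(x^{-1})\fg_\Z$ has no nonzero vector of norm less than $\delta$ form a compact set.

For $H'\in\fa$ and $u$ in an exterior power of $\fg$, consider the function
\begin{equation}\label{eq:functions}
k\mapsto\|\exp(-H')k^{-1}u\|^2
\end{equation}
on $K/M$. All these functions lie in one finite dimensional $K$-invariant space. The map $kM\mapsto\R kv_\chi$ is injective, so even polynomials in $kv_\chi$ are dense in $\mathrm C(K/M)$. Since isotypic components are finite dimensional, these polynomials contain every $K$-finite function. So there is $D$ such that each function \eqref{eq:functions} has the form $F(kv_\chi)$, with $F$ homogeneous of degree $2D$ on $V_\chi$. Let $\cP$ be the space of restrictions of such homogeneous polynomials to $Gv_\chi$, with the norm $\|F\|=\sup_k|F(kv_\chi)|$. Put $q=\max(\dim\cP,\dim V_\chi)$. For $g\in G$, we write $\hat g=g/\|g\|\in\operatorname{End}(V_\chi)$.

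\smallskip
\noindent\textbf{Step 1: contracting members of $\cE$.}
Let $h\in\Gamma$ be the square of a loxodromic element. The operators $\widehat{h^{\pm n}}$ converge to rank one operators $v^\pm\otimes f^\pm$, with $v^\pm\in\R Gv_\chi$. Since $\cE$ is generic, some $E\in\cE$ satisfies $f^+(gv^-)\ne0$ for all $g\in E$. For $g\in E$, the normalization of $h^ngh^{-n}$ then converges to a nonzero multiple of $v^+\otimes f^-$.

For $1\le m\le4q$, let $v_m$ and $f_m$ be the normalizations of $b_mv^+$ and $f^-\circ b_m^{-1}$, where $b_m\in\Gamma$. By Zariski density, we may choose the $b_m$ inductively so that any $q$ of the $v_m$ span $V_\chi$, any $q$ of the $f_m$ span $V_\chi^*$, and the evaluations at any $q$ of the $v_m$ span $\cP^*$. So there is $0<\eta<1$ such that for all $v\in V_\chi$, $f\in V_\chi^*$ and $F\in\cP$, each of the inequalities
\begin{equation}\label{eq:general}
|f_m(v)|\geq\eta\|v\|,\qquad|f(v_m)|\geq\eta\|f\|,\qquad|F(v_m)|\geq\eta\|F\|
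\end{equation}
fails for at most $q$ indices $m$. Fix $\delta>0$, sufficiently small in terms of $\eta$ and $\cP$ for the estimates below. For large $n$, the sets $E_m=b_mh^nEh^{-n}b_m^{-1}\in\cE$ satisfy
\[\forall g\in E_m,\qquad\min_\pm\|\hat g\pm v_m\otimes f_m\|\le\delta.\]
Let $B_m$ be the set of vectors in $\pm Kv_\chi$ at distance at most $\sqrt\delta$ from $\pm v_m$. None of these choices depends on $T$.

\smallskip
\noindent\textbf{Step 2: the tree.}
Put $\gamma_j=e$ for $j>J$. Consider sequences of indices $(m_j)_{j\geq1}$ such that
\[\|f_{m_j}\circ\hat\gamma_j\|\geq\eta\quad\text{and}\quad|f_{m_j}(\hat\gamma_jv_{m_{j+1}})|\geq\eta^2\qquad(j\geq1).\]
By \eqref{eq:general}, at each stage there are at least $2q$ possibilities for the next index. We retain exactly $2q$ of them. This defines a rooted tree, with boundary $\Xi$ and uniform measure $\mu$.

By Lemma \ref{lem:reduced}(ii), we may choose $g_j\in E_{m_j}$ as a function of $m_1,\dots,m_j$ so that, with $w_j=g_1\gamma_1\cdots g_j\gamma_j$, the number $\lambda(e,w_j\gamma_{j+1}\cdots\gamma_J)$ is nondecreasing for $0\le j\le J$. Thus, on every branch,
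\begin{equation}\label{eq:branch}
\lambda(e,\gamma_1\cdots\gamma_J)\le\lambda(e,w_J).
\end{equation}

For $v\in B_{m_{j+1}}$, the vector $\hat g_j\hat\gamma_jv$ is within $\delta$ of $\pm f_{m_j}(\hat\gamma_jv)v_{m_j}$, and $|f_{m_j}(\hat\gamma_jv)|\geq\eta^2/2$. Moreover, $\|\wedge^2\hat g_j\|\le\delta$. So, projectively, $g_j\gamma_j$ maps $B_{m_{j+1}}$ into $B_{m_j}$ and contracts distances by a factor at least two. The nested sets $w_jB_{m_{j+1}}$ therefore shrink to a line $\R k(\omega)v_\chi$, which depends continuously on $\omega\in\Xi$. As $\Xi$ is totally disconnected, we may take $k:\Xi\to K$ continuous.

We next show by induction on $j\geq0$, where $w_0=e$, that
\begin{equation}\label{eq:aligned}
\forall v\in B_{m_{j+1}},\qquad\|w_jv\|\geq\tfrac{\eta^2}8\|w_j\|.
\end{equation}
Put $a=\|w_{j-1}v_{m_j}\|$, so that $\|w_{j-1}\|\le8a/\eta^2$ by induction. For $\delta$ small, we have $\|w_{j-1}\hat g_j\hat\gamma_j\|\le2a$ and $\|w_{j-1}\hat g_j\hat\gamma_jv\|\geq\eta^2a/4$. This proves \eqref{eq:aligned}. Since $\|g_j\|\geq1$, it also gives
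\begin{equation}\label{eq:growth}
\|w_j\|\geq\tfrac{\eta^4}{32}\|w_{j-1}\|\,\|\gamma_j\|.
\end{equation}

\smallskip
\noindent\textbf{Step 3: proof of {\rm(i)} and {\rm(ii)} on every branch.}
Put $H=\sum_{j\le J}\kappa(\gamma_j)$, so that (i) holds. In this step, the constants $C$ are independent of $T$ and $J$. The line $\R k(\omega)v_\chi$ is the image under $w_J$ of a vector in $B_{m_{J+1}}$. So there are $k_0\in K$, $\sigma\in\fa$ and $n\in N$ with
\[w_Jk_0=k(\omega)\exp(\sigma)n,\qquad e^{\chi(\sigma)}=\|w_Jk_0v_\chi\|\geq\tfrac{\eta^2}8\|w_J\|.\]
Applying the transpose of $\exp(\sigma)n$ to $v_\chi$, we get $\|n^{\mathsf T}v_\chi\|\le8/\eta^2$. The map $n\mapsto n^{\mathsf T}v_\chi$ is proper, because the unipotent group $N^{\mathsf T}$ acts freely on the closed orbit $N^{\mathsf T}v_\chi$. Hence $|n|\le C$.

For every fundamental weight $\varpi$, we have $\varpi(\sigma)\le\varpi(\kappa(w_J))\le\varpi(H)+CJ$. On the other hand, \eqref{eq:growth} gives $\chi(\sigma)\geq\chi(H)-CJ$. Since $\chi$ is a combination of all the fundamental weights with positive coefficients, it follows that $\|\sigma-H\|\le CJ$. So $d(k(\omega)\exp H,w_J)\le CJ$. Together with \eqref{eq:branch} and $\lambda(e,k(\omega))=0$, this proves (ii).

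\smallskip
\noindent\textbf{Step 4: proof of {\rm(iii)} on some branch.}
Let $0\neq F\in\cP$. Let $Z$ be a cylinder of depth $j$, and put $F_j=F\circ\hat w_j$. For $\omega\in Z$, the vector $k(\omega)v_\chi$ is the normalization of $\hat w_jv$ for some $v\in B_{m_{j+1}}$. By \eqref{eq:aligned},
\[|F_j(v)|\le|F(k(\omega)v_\chi)|\le(8/\eta^2)^{2D}\|F_j\|.\]
By \eqref{eq:general}, on at least half of the children of $Z$ we have $|F(k(\omega)v_\chi)|\geq\frac\eta2\|F_j\|$. On every child we have $\|F_{j+1}\|\geq c_T\|F_j\|$ for a constant $0<c_T<1$, because $g_{j+1}\gamma_{j+1}$ ranges over a finite set depending only on $T$. By induction on $i\geq0$,
\[\mu\{\omega\in Z\mid|F(k(\omega)v_\chi)|<\tfrac\eta2c_T^{\,i}\|F_j\|\}\le2^{-i-1}\mu(Z).\]
So the square roots of the functions \eqref{eq:functions}, composed with $k(\cdot)$, satisfy \eqref{eq:good} with constants depending only on $T$. Taking $j=0$, we also get $\sup_\omega|F(k(\omega)v_\chi)|\geq\frac\eta2\|F\|$.

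Let $H'\in\fa^+$. In an exterior power of $\fg$, let $\pi$ be the orthogonal projection onto the sum of the lowest weight spaces of the irreducible summands. Then $\|\exp(-H')u\|\geq\|\pi u\|$. The $K$-translates of the range of $\pi$ span the whole space, so $\sup_k\|\pi k^{-1}u\|\geq c\|u\|$ for some $c>0$. Therefore, for nonzero integral $u$, the function \eqref{eq:functions} has norm bounded below, uniformly in $H'\in\fa^+$.

Theorem \ref{thm:KM} now applies to the lattices $\Ad(\exp(-H')k(\omega)^{-1})\fg_\Z$. It yields a compact set $\Omega$, depending only on $T$ and $\eps$, such that
\[\forall H'\in\fa^+,\qquad\mu\{\omega\mid\Gamma k(\omega)\exp H'\notin\Omega\}\le\eps.\]
Take $H'=H(t)$ and integrate over $t\in[0,\chi(H)]$. By Fubini's theorem, (iii) holds for some $\omega$.
\end{proof}

\section{A structure theorem for invariant convexities}\label{section:structure}

We now prove Theorem \ref{main structure}, with some additional information on $\Psi$.

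\begin{thm}\label{thm:structure}
Let $\cE$ be a generic convexity such that $\Gamma$ is not the hull of a finite set. Then there are $\alpha\in\Pi$ and $\psi:L\to\R$ such that
\begin{equation}\label{eq:psi}
\psi(e)=0,\qquad\psi(la_t)=\psi(l)+t,\qquad|\psi(l_1ll_2)-\psi(l)|\le|l_1|+|l_2|
\end{equation}
for all $l,l_1,l_2\in L$ and $t\in\R$, with the following property. The function $\Psi:G\to[-\infty,\infty)$ defined by $\Psi(u^-lu^+)=\psi(l)$ on $\cO$ and by $\Psi=-\infty$ elsewhere is continuous and satisfies \eqref{eq:main}.
\end{thm}

\begin{proof}
Let $\ell$ be the reduced distance of $d$. In the first part of the proof, we find a singular direction in which no segment can be shortened.

\begin{claim}\label{claim:tight}
There is $\alpha\in\Pi$ such that $\ell(x,xa_t)=t$ for all $x\in G$ and $t\geq0$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim:tight}]
Assume the contrary. For each $\alpha$, there is $t>0$ such that the continuous nonnegative function $x\mapsto t-\ell(x,xa_t)$ on $\Gamma\backslash G$ is not zero. By the triangle inequality and the theorems of Moore and Birkhoff, there is $0<c<1/3$ such that for every $\alpha$ and almost every $x$,
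\begin{equation}\label{eq:drift}
\limsup_{t\to\infty}\frac{\ell(x,xa_t)}t<1-3c.
\end{equation}

We pass to a metric that penalizes deep excursions into the cusps. For large $R$, let $|\gamma|_R$ be the minimum of $\sum_i|\eta_i|$ over all factorizations $\gamma=\eta_1\cdots\eta_p$ in $\Gamma$ with $|\eta_i|\le R$. By the theorem of Lubotzky--Mozes--Raghunathan \cite{LMR00}, the orbit map of $\Gamma$ into $G/K$ is a quasi-isometric embedding. So there is $C_0\geq1$ such that $|\gamma|\le|\gamma|_R\le C_0|\gamma|$ for all $\gamma$ and all large $R$. Define
\[\rho(x,y)=\min\Big\{C_0d(x,y),\ \min_{\gamma,\gamma'\in\Gamma}\big(C_0d(x,\gamma)+|\gamma^{-1}\gamma'|_R+C_0d(\gamma',y)\big)\Big\}.\]
This is a $\Gamma$-invariant pseudometric with $d\le\rho\le C_0d$ and $\rho(e,\gamma)=|\gamma|_R$. Let $\lambda$ be its reduced distance. If $x$ and $y$ are within $h$ of $\Gamma$ and $d(x,y)\le R-2h$, then $\rho(x,y)\le d(x,y)+(2C_0+2)h$. Applying this to the pairs $(x,\gamma y)$, we find that for $x$ and $y$ within $h$ of $\Gamma$,
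\[\ell(x,y)\le R-2h\quad\Longrightarrow\quad\lambda(x,y)\le\ell(x,y)+(2C_0+2)h.\]

Choose $h$ so that the set $\{x\mid d(x,\Gamma)>h\}$ has measure less than $c/(3C_0)$ in $\Gamma\backslash G$. Using \eqref{eq:drift}, choose $T_0\geq(2C_0+2)h/c$ so that, for every $\alpha$, we have $\ell(x,xa_{T_0})\le(1-3c)T_0$ outside a set of measure less than $c/(3C_0)$. Fix a large $R\geq T_0+2h$. Then $\lambda(x,xa_{T_0})\le(1-2c)T_0$ outside a set of measure less than $c/C_0$, and $\lambda(x,xa_{T_0})\le C_0T_0$ everywhere. So Proposition \ref{prop:segments} applies to every $\alpha$ with $b=1-c$.

Choose $T>R$ with $C_3/(T-R)\le c/4$, and take $\Omega$ from Proposition \ref{prop:stairs} with $\eps=c/(12C_0)$. By Lemma \ref{lem:reduced}(iii), there are $\gamma\in\Gamma$ with $r=\lambda(e,\gamma)=|\gamma|_R$ arbitrarily large. Grouping the factors of an optimal factorization, write $\gamma=\gamma_1\cdots\gamma_J$ with
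\[|\gamma_j|\le T,\qquad\sum_j|\gamma_j|\le r,\qquad J\le\frac r{T-R}+1.\]
Apply Proposition \ref{prop:stairs}, and then Proposition \ref{prop:segments} to each segment of the staircase. We obtain
\[r\le(1-c)r+3C_0\eps r+C_3J+O(1)\le(1-c/2)r+O(1),\]
where the error term does not depend on $\gamma$. This is absurd for large $r$.
\end{proof}

In the second part of the proof, we pass to the limit along the direction $\alpha$ given by Claim \ref{claim:tight}. For $x,y\in G$, the quantity $\ell(xa_{-t},ya_{t'})-t-t'$ is nonincreasing in $t$ and $t'$, by the triangle inequality. Set
\[\Phi(x,y)=\lim_{t,t'\to+\infty}\big(\ell(xa_{-t},ya_{t'})-t-t'\big)\in[-\infty,\infty).\]
This is a $\Gamma$-invariant Borel function, and $\Phi(x,x)=0$ by Claim \ref{claim:tight}. We have $\Phi(x,ya_t)=\Phi(x,y)+t$ and $\Phi(xa_t,y)=\Phi(x,y)-t$. Since $\ell$ is $1$-Lipschitz in each variable, multiplying $x$ or $y$ on the right by $l\in L$ changes $\Phi(x,y)$ by at most $|l|$. For the same reason, $\Phi(xu^-,yu^+)=\Phi(x,y)$ for $u^\pm\in U^\pm$. Finally, Lemma \ref{lem:reduced}(ii) gives
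\begin{equation}\label{eq:Phi}
\forall E\in\cE,\qquad\Phi(x,y)\le\max_{g\in E}\Phi(x,gy).
\end{equation}

For $l\in L$, the bounded function $x\mapsto\Phi(x,xl)$ on $\Gamma\backslash G$ is invariant under $(a_t)$. By Moore's theorem, it is almost everywhere equal to a constant $\psi(l)$. The properties of $\Phi$ listed above imply \eqref{eq:psi}. For $h=u^-lu^+\in\cO$ and almost every $x$, we have
\[\Phi(x,xh)=\Phi(xu^-,xu^-l)=\Psi(h).\]
By Fubini's theorem, $\Phi(x,y)=\Psi(x^{-1}y)$ for almost every $(x,y)$. So \eqref{eq:Phi} implies that \eqref{eq:main} holds almost everywhere. It only remains to show that $\Psi$ is continuous.

Continuity on $\cO$ follows from \eqref{eq:psi}. Since $\ell\le d$, we have $\Psi(h)\le|a_tha_t|-2t$ for all $h\in G$ and $t\geq0$. Let $h_0\notin\cO$, so that $h_0\in Q^-wQ$ for some $w\in W\setminus W_L$. As $t\to+\infty$,
\[|a_th_0a_t|\le|a_twa_t|+O(1)=t\max_{w'\in W}\chi\big(w'(H_\alpha+wH_\alpha)\big)+O(1).\]
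Since $\chi$ is strictly dominant and $wH_\alpha\neq H_\alpha$, this maximum is less than $2$. Therefore
\[\limsup_{h\to h_0}\Psi(h)\le\inf_{t\geq0}\big(|a_th_0a_t|-2t\big)=-\infty.\qedhere\]
\end{proof}

\section{Proofs of the main results}\label{section:results}

\subsection{Proof of Theorem \ref{main diffuse}}

We first prove a lemma on flag manifolds. It is false in rank one.

\begin{lem}\label{lem:flags}
Assume that $\alpha$ belongs to a simple factor of real rank at least two. Then there are $s\in\Gamma$ and $x,y\in G$ such that $x^{-1}y\in\cO$, $x^{-1}sy\notin\cO$ and $x^{-1}s^{-1}y\notin\cO$.
\end{lem}

\begin{proof}
Say that $xQ^-$ and $yQ$ are \emph{opposite} if $x^{-1}y\in\cO$. Call a triple $(\zeta_-,\zeta,\zeta_+)\in(G/Q)^3$ \emph{good} if some point of $G/Q^-$ is opposite to $\zeta$, but to neither $\zeta_-$ nor $\zeta_+$.

The $W$-orbit of $H_\alpha$ has sum zero and spans a space of dimension at least two. So $[W:W_L]\geq3$, and we may pick $w\notin W_L\cup w_0W_L$. Then $wQ^-$ is opposite to neither $Q$ nor $w_0Q$. The orbit $Y=G\cdot(Q,w_0Q)$ is open and conull in $(G/Q)^2$. Each point of $G/Q^-$ is opposite to almost every point of $G/Q$. By Fubini's theorem, almost every triple is good.

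Consider the analytic map $(s,\zeta)\mapsto(s^{-1}\zeta,\zeta,s\zeta)$ on the connected manifold $G\times G/Q$. Its image contains every triple with $(\zeta_-,\zeta)\in Y$ and $(\zeta,\zeta_+)\in Y$. By Sard's theorem it is a submersion at some point, and hence almost everywhere. So the set of $s\in G$ for which some triple $(s^{-1}\zeta,\zeta,s\zeta)$ is good is conull. This set is semialgebraic, so its complement is not Zariski dense. Therefore it meets $\Gamma$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main diffuse}]
Assume first that $G$ has trivial center. The convexity $\cE=\{\{s,s^{-1}\}\mid s\in\Gamma\setminus\{e\}\}$ is generic because $\Gamma$ is Zariski dense. Its hulls are obtained by repeatedly taking midpoints. Suppose that $\Gamma$ is not the hull of a finite set. Theorem \ref{thm:structure} provides $\alpha$, $\psi$ and $\Psi$ such that
\begin{equation}\label{eq:midpoint}
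\forall s\in\Gamma,\ \forall x,y\in G,\qquad\Psi(x^{-1}y)\le\max\big(\Psi(x^{-1}sy),\Psi(x^{-1}s^{-1}y)\big).
\end{equation}
By Lemma \ref{lem:flags}, $\alpha$ belongs to a simple factor $G_1$ of rank one. Write $G=G_1\times G'$. Then $L=L_1\times G'$, where $L_1$ is the product of $\{a_t\}$ and a subgroup of $K$. Moreover, $\cO=\cO_1\times G'$, where $\cO_1$ is the big cell of $G_1$. By \eqref{eq:psi},
\[\Psi(h_1,h')=\Psi(h_1,e)+\psi(h').\]

\begin{claim}\label{claim:bounded}
The function $\psi$ is bounded above on $G'$.
\end{claim}

\begin{proof}[Proof of Claim \ref{claim:bounded}]
Let $s=(s_1,s')\in\Gamma$ be loxodromic. In rank one, two boundary points are opposite exactly when they are distinct. Since $s_1$ moves some boundary point, there are $x_1,y_1\in G_1$ with $x_1^{-1}y_1\in\cO_1$ and $x_1^{-1}s_1y_1\notin\cO_1$. For $x'\in G'$, apply \eqref{eq:midpoint} to $x=(x_1,x')$ and $y=(y_1,s'x')$. We get
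\[\Psi(x_1^{-1}y_1,e)+\psi(x'^{-1}s'x')\le\Psi(x_1^{-1}s_1^{-1}y_1,e).\]
So $\psi$ is bounded above on the conjugacy class of $s'$. As $s'$ is loxodromic, this class contains a coset of $N'=N\cap G'$. By \eqref{eq:psi}, $\psi$ is bounded above on $K'N'K'$, where $K'=K\cap G'$. By Kostant's theorem \cite{Ko73}, $K'N'K'=G'$.
\end{proof}

Let $w_1\in G_1$ represent the nontrivial element of the Weyl group of $G_1$. Neither $w_1$ nor $w_1^{-1}$ lies in $\cO_1$. The projection of $\Gamma$ to $G_1$ is dense, so there are $s_n\in\Gamma$ whose first components tend to $w_1$. By Claim \ref{claim:bounded} and continuity of $\Psi$, we have $\Psi(s_n^{\pm1})\to-\infty$. This contradicts \eqref{eq:midpoint} with $x=y=e$.

We have shown that $\Gamma=\hull B$ for a finite set $B$. If $G$ has finite center, apply this to the image of $\Gamma$ in the adjoint group, and take for $B$ the preimage of the resulting finite set. Midpoints lift, so again $\Gamma=\hull B$.

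Finally, fix $s\neq e$. Each of the finitely many elements $bs^{\pm1}$, $b\in B$, is obtained from $B$ by finitely many midpoint operations. Let $X$ consist of $B$ and of all elements produced by these operations. Every point of $X\setminus B$ is the midpoint of two points of $X$ by construction. Every $b\in B$ is the midpoint of $bs\in X$ and $bs^{-1}\in X$. So the nonempty finite set $X$ has no extreme point.
\end{proof}

\subsection{Proof of Theorem \ref{main semigroup}}

\begin{proof}
Assume first that $G$ has trivial center, and let $S\neq\{e\}$ be a nonempty conjugation invariant subsemigroup. Its Zariski closure is a closed subsemigroup of an algebraic group, and hence a subgroup. This subgroup is normal because $\Gamma$ is Zariski dense, and it projects nontrivially to every simple factor. So $S$ is Zariski dense, and the convexity $\cE=\{\{s\}\mid s\in S\}$ is generic.

The second alternative of Theorem \ref{main structure} cannot hold. Indeed, $S$ meets the Zariski open set $Qw_0Q$, say in $s=q_1w_0q_2$. Taking $x=q_1$ and $y=e$, we have $x^{-1}y\in Q\subset\cO$ and $x^{-1}sy\in w_0Q$, which is disjoint from $\cO$. This contradicts \eqref{eq:main}.

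So $\Gamma=\hull B$ for a finite set $B$. Define a preorder by $\gamma\preceq\gamma'$ if $\gamma^{-1}\gamma'\in S\cup\{e\}$. The hull of $B$ is the set of elements lying below some element of $B$. Let $b$ be maximal in $B$, and let $s\in S$. There is $b'\in B$ with $b\preceq bs\preceq b'$. By maximality $b'\preceq b$, so $bs\preceq b$ and $s^{-1}\in S\cup\{e\}$. Thus $S$ is a subgroup. It has finite index because $\Gamma=BS$.

Now let $G$ have finite center. If $S$ is central, it is finite and hence a subgroup. Otherwise its image in the adjoint group is a finite index subgroup of the image of $\Gamma$. Given $s\in S$, there is then $s'\in S$ such that $ss'$ is central. So $(ss')^n=e$ for some $n\geq1$, and $s^{-1}\in S$. Thus $S$ is a subgroup of finite index.
\end{proof}

\subsection{Proof of Corollary \ref{main orders}}

\begin{proof}
(i) For a locally invariant order, a maximal element of a finite set is extreme. So no such order exists, by Theorem \ref{main diffuse}. A left invariant total order is locally invariant, since one of $s$ and $s^{-1}$ is positive for every $s\neq e$.

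(ii) By Theorem \ref{main semigroup}, the semigroup generated by the conjugates of $s$ is a group, so it contains $e$. If $s\succ e$ for a bi-invariant partial order, then every nonempty product of conjugates of $s$ is $\succ e$, which is impossible.
\end{proof}

\begin{thebibliography}{LMR00}

\bibitem[AMS95]{AMS95} H. Abels, G. A. Margulis, G. A. Soifer, \emph{Semigroups containing proximal linear maps.} Israel J. Math. \textbf{91} (1995), 1--30.

\bibitem[BH19]{BH19} R. Boutonnet, C. Houdayer, \emph{Stationary characters on lattices of semisimple Lie groups.} Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{133} (2021), 1--46.

\bibitem[Bo00]{Bo00} B. H. Bowditch, \emph{A variation on the unique product property.} J. London Math. Soc. \textbf{62} (2000), 813--826.

\bibitem[BFH22]{BFH22} A. Brown, D. Fisher, S. Hurtado, \emph{Zimmer's conjecture: subexponential growth, measure rigidity, and strong property (T).} Ann. of Math. \textbf{196} (2022), 891--940.

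\bibitem[Ch06]{Ch06} I. M. Chiswell, \emph{Locally invariant orders on groups.} Internat. J. Algebra Comput. \textbf{16} (2006), 1161--1179.

\bibitem[DM93]{DM93} S. G. Dani, G. A. Margulis, \emph{Limit distributions of orbits of unipotent flows and values of quadratic forms.} Adv. Soviet Math. \textbf{16} (1993), 91--137.

\bibitem[De97]{De97} T. Delzant, \emph{Sur l'anneau d'un groupe hyperbolique.} C. R. Acad. Sci. Paris \textbf{324} (1997), 381--384.

\bibitem[DH20]{DH20} B. Deroin, S. Hurtado, \emph{Non left-orderability of lattices in higher rank semi-simple Lie groups.} arXiv:2008.10687.

\bibitem[KR16]{KR16} S. Kionke, J. Raimbault, \emph{On geometric aspects of diffuse groups.} With an appendix by N. Dunfield. Doc. Math. \textbf{21} (2016), 873--915.

\bibitem[Kl08]{Kl08} D. Kleinbock, \emph{An extension of quantitative nondivergence and applications to Diophantine exponents.} Trans. Amer. Math. Soc. \textbf{360} (2008), 6497--6523.

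\bibitem[KLW04]{KLW04} D. Kleinbock, E. Lindenstrauss, B. Weiss, \emph{On fractal measures and Diophantine approximation.} Selecta Math. \textbf{10} (2004), 479--523.

\bibitem[KM98]{KM98} D. Kleinbock, G. A. Margulis, \emph{Flows on homogeneous spaces and Diophantine approximation on manifolds.} Ann. of Math. \textbf{148} (1998), 339--360.

\bibitem[Ko73]{Ko73} B. Kostant, \emph{On convexity, the Weyl group and the Iwasawa decomposition.} Ann. Sci. \'Ecole Norm. Sup. \textbf{6} (1973), 413--455.

\bibitem[LW08]{LW08} L. Lifschitz, D. Witte Morris, \emph{Bounded generation and lattices that cannot act on the line.} Pure Appl. Math. Q. \textbf{4} (2008), 99--126.

\bibitem[LW14]{LW14} P. Linnell, D. Witte Morris, \emph{Amenable groups with a locally invariant order are locally indicable.} Groups Geom. Dyn. \textbf{8} (2014), 467--478.

\bibitem[LMR00]{LMR00} A. Lubotzky, S. Mozes, M. S. Raghunathan, \emph{The word and Riemannian metrics on lattices of semisimple groups.} Publ. Math. Inst. Hautes \'Etudes Sci. \textbf{91} (2000), 5--53.

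\bibitem[MY26]{MY26} S. Machado, Y. Yifrach, \emph{Local spectral gap and the Stuck--Zimmer conjecture.} arXiv:2609.39424.

\bibitem[Ma91]{Ma91} G. A. Margulis, \emph{Discrete subgroups of semisimple Lie groups.} Springer, 1991.

\bibitem[NZ02]{NZ02} A. Nevo, R. J. Zimmer, \emph{A structure theorem for actions of semisimple Lie groups.} Ann. of Math. \textbf{156} (2002), 565--594.

\bibitem[Ra91]{Ra91} M. Ratner, \emph{On Raghunathan's measure conjecture.} Ann. of Math. \textbf{134} (1991), 545--607.

\bibitem[Sh96]{Sh96} N. A. Shah, \emph{Limit distributions of expanding translates of certain orbits on homogeneous spaces.} Proc. Indian Acad. Sci. Math. Sci. \textbf{106} (1996), 105--125.

\bibitem[SZ94]{SZ94} G. Stuck, R. J. Zimmer, \emph{Stabilizers for ergodic actions of higher rank semisimple groups.} Ann. of Math. \textbf{139} (1994), 723--747.

\bibitem[Wi94]{Wi94} D. Witte, \emph{Arithmetic groups of higher $\mathbf Q$-rank cannot act on $1$-manifolds.} Proc. Amer. Math. Soc. \textbf{122} (1994), 333--340.

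\bibitem[Wi98]{Wi98} D. Witte, \emph{Products of similar matrices.} Proc. Amer. Math. Soc. \textbf{126} (1998), 1005--1015.

\bibitem[Zi84]{Zi84} R. J. Zimmer, \emph{Ergodic theory and semisimple groups.} Birkh\"auser, 1984.

\end{thebibliography}

\end{document}
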